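\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}_s}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cs}{\overline{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Resolution and drift of crystal dislocations]{Resolution into transition layers and drift\\ for crystal dislocation dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the stress-free Peierls--Nabarro equation of any order $2s\in(0,2)$, for all bounded initial data whose values near $\pm\infty$ are attracted by wells of the potential. No small parameter and no symmetry are assumed. Every solution resolves into equally oriented transition layers, whose positions we compute to second order. Two solutions with the same wells at infinity approach each other, up to a translation, at a rate that we show to be optimal.

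When the number of layers is odd, the solution was expected to converge locally to a single heteroclinic. We prove this if $s>1/2$ or the potential is even. If $s\le1/2$ and there are at least three layers, we show that it fails for an open and dense set of potentials, because the central layer escapes to infinity.
\end{abstract}
\maketitle

\section{Introduction}

The plastic deformation of a crystal is carried by line defects called dislocations. In the model of Peierls and Nabarro, a family of parallel dislocations in a slip plane is encoded by a scalar function which measures the displacement of the atoms. Its integer values correspond to a perfect lattice, and each transition between consecutive integers is a dislocation. This paper describes what is left of an arbitrary initial defect after a long time.

In the absence of external stress, the dislocation function solves
\begin{equation}\label{eq}
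\begin{cases}
\partial_t v=\I v-W'(v)&\text{in }(0,+\infty)\times\R,\\
v(0,\cdot)=v^0&\text{on }\R,
\end{cases}
\end{equation}
where $s\in(0,1)$,
$$\I f(x):=\frac12\int_\R\frac{f(x+y)+f(x-y)-2f(x)}{|y|^{1+2s}}\,dy,$$
and, for some $\alpha\in(0,1)$,
\begin{equation}\label{Wass}
W\in C^{3,\alpha}(\R)\text{ is $1$-periodic},\quad W=0\text{ on }\Z,\quad W>0\text{ on }\R\setminus\Z,\quad \beta:=W''(0)>0.
\end{equation}
The equation is often written for $v_\ep(t,x):=v(t/\ep^{1+2s},x/\ep)$, where $\ep$ is the lattice spacing. Our assumptions on $v^0$ are invariant under dilations, so our results apply to every $\ep>0$.

A single dislocation at rest is described by the layer solution $u$ of \cite{cs,psv}, characterized by
\begin{equation}\label{u}
\I u=W'(u),\quad u'>0,\quad u(-\infty)=0,\quad u(0)=\tfrac12,\quad u(+\infty)=1.
\end{equation}
By \cite{gm,dpv,dfv}, as $\ep\to0$ the centers $\xi_1<\dots<\xi_l$ of $l$ such layers follow the system
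\begin{equation}\label{ode}
\dot\xi_i=F_i(\xi):=\gamma\sum_{j\ne i}k(\xi_i-\xi_j),\qquad k(x):=\frac{x}{2s|x|^{1+2s}},\qquad \gamma:=\Big(\int_\R (u')^2\Big)^{-1}.
\end{equation}
Layers of opposite orientations attract each other and collide \cite{pv2,pv3}. For $s=1/2$, the limit $\ep\to0$ was continued through all collisions in \cite{mp}.

The limit $t\to+\infty$ was studied by Patrizi and Valdinoci \cite{pv}. They take $\ep$ small and start from a finite superposition of layers, in which the increasing ones outnumber the decreasing ones by $l$. If $l=0$, the solution decays exponentially \cite[Theorem 1.4]{pv}. If $l>0$, they describe it on bounded sets \cite[Theorem 1.6]{pv}: for $l=2m$ one has $v_\ep-m=O(t^{-2s/(1+2s)})$, and for $l=2m+1$ the function $v_\ep-m$ lies, up to the same error, between two layers which move apart like a small multiple of $t^{1/(1+2s)}$. This suggests convergence to a single heteroclinic in the odd case (see the introductions of \cite{pv,cdd}), but does not prove it.

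Cozzi, D\'avila and del Pino \cite{cdd} then constructed, for even $W\in C^{4,1}$, particular solutions which stay uniformly close to $l$ diverging layers. For $s>1/2$ they proved that these solutions are asymptotically stable under small, decaying, odd perturbations. To our knowledge, these are the most precise results available for $l\ge2$. For related results with classical diffusion, see \cite{bs,risler}.

Here we treat all $s$, all potentials \eqref{Wass} and general data. Let $r_-<0<r_+$ be the critical points of $W$ closest to $0$, so that $(r_-,r_+)$ is the basin of attraction of $0$ for $\dot h=-W'(h)$. For an integer $l\ge0$, let $\D_l$ be the set of bounded measurable functions $v^0$ such that
$$r_-<\liminf_{x\to-\infty}v^0\le\limsup_{x\to-\infty}v^0<r_+,\qquad l+r_-<\liminf_{x\to+\infty}v^0\le\limsup_{x\to+\infty}v^0<l+r_+ .$$
Any other pair of wells is reduced to this one by adding an integer and reflecting $x$. These classes contain the stress-free data of \cite{pv} and those of \cite{cdd}. If $v^0$ has limits at $\pm\infty$, these evolve by $\dot h=-W'(h)$, and then $v^0\in\D_l$ is also necessary for the conclusions of Theorems \ref{T1} and \ref{T2} below. We write $\|\cdot\|$ for the norm of $L^\infty(\R)$.

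\subsection{The balanced case and the case of one layer}

\begin{thm}\label{T1}
Assume \eqref{Wass} and let $v$ solve \eqref{eq}. If $v^0\in\D_0$, then $\|v(t)\|\le Ce^{-\beta t}$. If $v^0\in\D_1$, then $\|v(t)-u(\cdot-a)\|\le Ce^{-\mu t}$ for some $a\in\R$ and $\mu>0$.
\end{thm}

Constant data show that the exponent $\beta$ is optimal. Results of the second type are known in the bistable setting, see \cite{ak,mnw,gl}. We include this case because it comes out of our argument and is needed later.

\subsection{The unbalanced case}
Let $l\ge2$ and
$$p:=\frac1{1+2s}.$$
By \cite[Proposition 4.1]{cdd}, there is a unique $b\in\R^l$ with $b_1<\dots<b_l$ such that $bt^p$ solves \eqref{ode}, that is, $F(b)=pb$. By uniqueness, $b_{l+1-i}=-b_i$. Let $\psi$ be the corrector introduced in \cite{gm}, normalized as follows:
\begin{equation}\label{psi}
\I\psi-W''(u)\psi=u'+\frac{W''(u)-\beta}{\gamma\beta},\qquad \psi(\pm\infty)=0,\qquad\int_\R\psi u'=0 .
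\end{equation}
The second order of the motion involves the two constants
\begin{equation}\label{kappa}
\kappa:=2\gamma\int_\R u'\psi',\qquad \lambda:=-\frac{2\pi\,\Gamma(4s)\cot(\pi s)}{\beta\,\Gamma(1+2s)^2}.
\end{equation}
Notice that $\kappa=0$ if $W$ is even, and $\lambda=0$ if $s=1/2$. Define a matrix $M$ and a vector $\mathfrak f$ by
$$(Mh)_i:=\gamma\sum_{j\ne i}\frac{h_i-h_j}{|b_i-b_j|^{1+2s}},\qquad
\mathfrak f_i:=\kappa p^2b_i^2+\gamma\lambda\sum_{j\ne i}\frac{\sgn(i-j)}{|b_i-b_j|^{4s}}.$$
For $s\ne1/2$ we set $e:=(2p-1+M)^{-1}\mathfrak f$; the inverse exists by Lemma \ref{Lode}. Our main result is the following.

\begin{thm}\label{T2}
Assume \eqref{Wass}, let $l\ge2$ and let $v$ solve \eqref{eq} with $v^0\in\D_l$. Then there exist $\nu>0$, $a\in\R$ and $C^1$ functions $\xi_1(t)<\dots<\xi_l(t)$ such that, as $t\to+\infty$ and uniformly in $x\in\R$,
\begin{equation}\label{res}
v(t,x)=\sum_{i=1}^l u(x-\xi_i(t))-pt^{p-1}\sum_{i=1}^l b_i\,\psi(x-\xi_i(t))+O(t^{p-1-\nu}),
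\end{equation}
and
\begin{equation}\label{pos}
\xi_i(t)=\begin{cases}
b_it^p+e_it^{2p-1}+a+O(t^{2p-1-\nu})&\text{if }s\ne\frac12,\\[4pt]
b_i\sqrt t+\dfrac{\kappa\gamma(l-1)}4\log t+\dfrac{\kappa b_i^2}4+a+O(t^{-\nu})&\text{if }s=\frac12 .
\end{cases}
\end{equation}
\end{thm}

Here $2p-1=\frac{1-2s}{1+2s}$, and $a$ is the only coefficient which depends on $v^0$. When $s<1/2$ the remainder in \eqref{pos} may be unbounded, and then it absorbs $a$. Even in that range, the solution remembers nothing of its initial datum but one translation:

\begin{thm}\label{T3}
Assume \eqref{Wass}, let $l\ge2$ and let $v$ and $\tilde v$ be solutions with initial data in $\D_l$. Then there exist $a\in\R$ and $C>0$ such that
$$\|v(t,\cdot)-\tilde v(t,\cdot-a)\|\le Ct^{-\frac{2s}{1+2s}}\qquad\text{for all }t\ge1 .$$
The rate is optimal: it is attained when $\tilde v(t,x)=v(t+1,x)$.
\end{thm}

In particular, the solutions of \cite{cdd} attract all of $\D_l$ modulo translations, for every $s\in(0,1)$.

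\subsection{The limit on bounded sets}
We can now return to the setting of \cite[Theorem 1.6]{pv}.

\begin{thm}\label{T4}
Let $v$ be as in Theorem \ref{T2}. The following hold as $t\to+\infty$, locally uniformly in $x$.
\begin{itemize}
\item[(i)] If $l=2m$, then
$$v(t,x)-m=\begin{cases}O(t^{-\frac{4s}{1+2s}})&\text{if }s<1/2,\\ O\big((1+|\kappa|\log t)/t\big)&\text{if }s=1/2,\\ O(1/t)&\text{if }s>1/2.\end{cases}$$
\item[(ii)] Let $l=2m+1$. If $s>1/2$, or $s=1/2$ and $\kappa=0$, or $W$ is even, then $v(t,x)\to m+u(x-a)$ for some $a\in\R$.
\item[(iii)] Let $l=2m+1$ and $s\le1/2$. If $\kappa>0$, then $\xi_{m+1}(t)\to+\infty$ and $v(t,x)\to m$. If $\kappa<0$, then $\xi_{m+1}(t)\to-\infty$ and $v(t,x)\to m+1$.
\end{itemize}
\end{thm}

For $s\le1/2$, the behavior in (iii) is the typical one:

\begin{thm}\label{T5}
For every $s\in(0,1)$, the potentials with $\kappa\ne0$ form an open and dense subset, in the $C^3$ topology, of the set $\W$ of potentials satisfying \eqref{Wass}.
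\end{thm}

Thus, for odd $l\ge3$, convergence to a fixed heteroclinic holds for all potentials if and only if $s>1/2$. Heuristically, a layer to which \eqref{ode} assigns the velocity $c$ really moves with velocity $c+\kappa c^2$. The outer layers travel in opposite directions, but this correction pushes all of them the same way, and they drag the central layer along.

We do not decide whether the central layer converges in the non-generic case in which $s<1/2$, $\kappa=0$ and $W$ is not even. Nor do we consider the transient regime of collisions, which is studied in \cite{pv} also under an external stress.

The paper is organized as follows. Section \ref{S2} contains the estimates on one layer and on superpositions of distant layers. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S3}, and Theorems \ref{T3}, \ref{T4} and \ref{T5} in Sections \ref{S4}, \ref{S5} and \ref{S6}. The proof that $\kappa$ does not vanish identically is in the Appendix.

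\section{Preliminary observations}\label{S2}

We write $\ip{f,h}:=\int_\R fh$ and $\ip x:=1+|x|$, and $H$ is the Heaviside function. The positive constants $C$, $c$ and the small positive exponent $\nu$ may change from line to line.

\subsection{Toolbox}
Let $P_t$ be the heat kernel of $\I$, whose Fourier transform is $\exp\big(-\frac{\pi t|\cdot|^{2s}}{\Gamma(1+2s)\sin(\pi s)}\big)$. We use the following classical facts on symmetric stable densities, see \cite{zol}. The function $P_t(x)=t^{-\frac1{2s}}P_1(t^{-\frac1{2s}}x)$ is an even probability density, decreasing in $|x|$ and smooth with integrable derivatives. Moreover $c\le\ip x^{1+2s}P_1(x)\le C$, and the asymptotic series of $P_1$ gives, after scaling,
\begin{equation}\label{heat}
P_t(x)=t|x|^{-1-2s}+2s\beta\lambda\,t^2|x|^{-1-4s}+O(t^3|x|^{-1-6s})\qquad\text{for all }t>0,\ x\ne0 .
\end{equation}
Splitting the integrals at $|x-y|=|x|/2$, and using $P_t(x)\le Ct|x|^{-1-2s}$, one finds
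\begin{align}
\int_\R P_t(y)\ip{x-y}^{-q}\,dy&\le C(1+t)\ip x^{-q}&&\text{if }0<q\le1+2s,\label{conv}\\
\int_{|y|\ge R}\ip{x-y}^{-2s}\ip y^{-1-2s}\,dy&\le C|x|^{-2s}R^{-s}&&\text{if }1\le R\le|x|.\label{conv2}
\end{align}

Evolution equations are understood through Duhamel's formula. Problem \eqref{eq} has a unique solution and satisfies the comparison principle. The solution is bounded, since integer constants are solutions. Each use of Duhamel's formula gains any number of derivatives smaller than $2s$. Hence, for $t\ge1$, $v(t)$ is bounded in $C^\vartheta(\R)$ for every $\vartheta<2+\alpha+2s$, in terms of $\|v^0\|$. In particular $v_t$, $v_x$, $v_{xx}$ are bounded, the equation can be differentiated twice in $x$, and space-time translates of $v$ converge locally uniformly, along subsequences, to solutions.

If $A_0\le A(t,x)\le A_1$, the evolution operator $S(t,\tau)$ of $\partial_t-\I+A$ satisfies, by comparison,
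\begin{equation}\label{kato}
e^{-A_1(t-\tau)}P_{t-\tau}*f\le S(t,\tau)f\le e^{-A_0(t-\tau)}P_{t-\tau}*f\qquad\text{for }f\ge0.
\end{equation}
This applies to the difference of two solutions of \eqref{eq}, with $|A|\le\|W''\|$.

Set $G:=\int_0^\infty e^{-\beta t}P_t\,dt$. For bounded $f$ and $h$, the equation $\beta f-\I f=h$ holds in the sense of distributions if and only if $f=G*h$. Convolution with $G$ also gains any number of derivatives smaller than $2s$.

\begin{lem}[\cite{cs,psv}; see {\cite[Lemma 2.1]{pv}}]\label{Lu}
Problem \eqref{u} has a unique solution, and $g:=u'$ satisfies $c\le\ip x^{1+2s}g(x)\le C$.
\end{lem}

In particular $\tilde u:=u-H=O(\ip x^{-2s})$. Since $\ip{x-y}\le\ip x\ip y$, we also have $P_1(x-y)\ge c\,g(x)g(y)$. So, if $A\le\|W''\|$, \eqref{kato} gives a lower bound valid on the whole line:
\begin{equation}\label{doeblin}
S(t+1,t)f\ge c\,\ip{f,g}\,g\qquad\text{for }f\ge0 .
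\end{equation}

The next lemma computes the force between two layers. Estimates like \eqref{tail} appear in \cite{gm,dpv,dfv,cdd}.

\begin{lem}\label{Ltail}
Let $\omega:=(1-W''(u)/\beta)g$. For $|x|\ge2$,
\begin{align}
\tilde u(x)&=-k(x)/\beta+O(|x|^{-4s}+|x|^{-1-2s}),\label{tail}\\
-\int_\R W'(u(x+y))\,\omega(y)\,dy&=k(x)+\lambda\sgn(x)|x|^{-4s}+O(|x|^{-4s-\nu}).\label{pair}
\end{align}
\end{lem}

\begin{proof}
We have $u-W'(u)/\beta=H*\omega$, $\int\omega=1$ and $\omega=O(\ip x^{-1-4s})$. Equation \eqref{u} reads $u=\beta G*H*\omega$. Therefore
$$W'(u)=-J*\omega,\qquad J(x):=\beta(H-\beta G*H)(x)=\beta^2\sgn(x)\int_{|x|}^\infty G .$$
The function $J$ is bounded, and by \eqref{heat} we have $J=k_2+O(|x|^{-6s})$, where $k_2:=k+\lambda\sgn(x)|x|^{-4s}$.

In $\int J(x-y)\omega(y)\,dy$, the region $|y|>|x|/2$ contributes $O(|x|^{-5s})$ by \eqref{conv2}. In the other region we write $k_2(x-y)=k_2(x)-yk_2'(x)+O(y^2|x|^{-2-2s})$. Since $2+2s>4s$, we obtain
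$$J*\omega(x)=k_2(x)-k_2'(x)\int_{|y|\le|x|/2}y\,\omega(y)\,dy+O(|x|^{-4s-\nu}).$$
The middle term is $O(|x|^{-1-2s}+|x|^{-5s})$, and \eqref{tail} follows because $W'(u)=\beta\tilde u+O(\tilde u^2)$. The left side of \eqref{pair} is $J*\omega_2$, where $\omega_2:=\omega*\omega(-\,\cdot)$. This function has the same integral and the same decay as $\omega$, so the same expansion applies. As $\omega_2$ is even, the middle term now vanishes.
\end{proof}

\begin{lem}\label{Ldecay}
Let $t_0\ge1$, let $y_1,\dots,y_l$ be Lipschitz functions on $[t_0,\infty)$, and let $\Phi:=t^{-\vartheta}\sum_j\ip{x-y_j(t)}^{-q}$, with $\vartheta\ge0$ and $0<q\le1+2s$. Let $A$ be bounded, and suppose that, for some $R$, $A\ge\beta/2$ where $\min_j|x-y_j(t)|\ge R$. If
$$f=O(t^{-\vartheta})\quad\text{and}\quad f_t-\I f+Af=O(\Phi+e^{-\beta t/4})\qquad\text{for }t\ge t_0,$$
then $f=O(\Phi+e^{-\beta t/4})$.
\end{lem}

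\begin{proof}
Replacing $A$ by $\max\{A,\beta/2\}$ changes the right side of the equation by $O(\Phi)$. The claim then follows from Duhamel's formula, \eqref{kato}, \eqref{conv} and the bound $\Phi(\tau,x)\le C(1+t-\tau)^{q+\vartheta}\Phi(t,x)$ for $t_0\le\tau\le t$.
\end{proof}

\subsection{The linearization at one layer}
Let $L:=-\I+W''(u)$, so that $Lg=0$. If $f_1,f_2,Lf_1,Lf_2$ are bounded and $f_1,Lf_1$ are integrable, then $\ip{Lf_1,f_2}=\ip{f_1,Lf_2}$, as one sees by writing $f_i=G*(\beta f_i-\I f_i)$. The next proof is a version of the Doeblin--Harris argument for Markov chains, see \cite{hm}.

\begin{lem}\label{Lgap}
For all bounded $f$ and $t\ge0$ we have $\|e^{-tL}f-\gamma\ip{f,g}g\|\le Ce^{-ct}\|f\|$.
\end{lem}

\begin{proof}
The flow fixes $g$ and preserves $\ip{f,g}$, so we may assume $\ip{f,g}=0$ and $\|f\|\le1$. If in addition $|f|\le Kg$, then \eqref{doeblin} applied to $Kg\pm f$ gives $|e^{-L}f|\le(1-c)Kg$, and so $|e^{-tL}f|\le CKe^{-ct}g$.

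In general, choose $K$ with $W''(u)+\frac\beta2Kg\ge\frac\beta2$. Then $e^{-\beta t/2}+K(1-e^{-\beta t/2})g$ is a supersolution, whence $|e^{-tL}f|\le e^{-\beta t/2}+Kg$. This bound does not use $\ip{f,g}=0$, so the semigroup is bounded on $L^\infty$. It also lets us write $e^{-tL}f=f_1+f_2$, with $\|f_1\|\le Ce^{-\beta t/2}$ and $|f_2|\le Cg$. Since $\ip{f_2,g}=-\ip{f_1,g}$, we can move a multiple of $g$ from $f_2$ to $f_1$ and assume $\ip{f_2,g}=0$. The first case then gives $\|e^{-2tL}f\|\le Ce^{-ct}$.
\end{proof}

Thus the bounded kernel of $L$ is $\R g$. For bounded $h$ with $\ip{h,g}=0$, the function
$$L^{-1}h:=\int_0^\infty e^{-tL}h\,dt$$
is the only bounded solution of $Lf=h$ with $\ip{f,g}=0$, and $\|L^{-1}h\|\le C\|h\|$. Lemma \ref{Ldecay}, applied to functions independent of $t$, shows that $L^{-1}$ preserves the decay $O(\ip x^{-q})$ for $0<q\le1+2s$. It also preserves
$$Y:=\{f\in C^1(\R):\ \|f\|+\|f'/g\|<\infty\}.$$
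Indeed, if $h\in Y$, then $f=L^{-1}h$ has a bounded continuous derivative, by iterating $f=G*(h+(\beta-W''(u))f)$, and $Lf'=h'-W'''(u)gf=O(g)$.

We apply this to $Lg'=-W'''(u)g^2$ and to \eqref{psi}, whose right side is orthogonal to $g$. We find that $\psi$ exists, is unique, and
\begin{equation}\label{psidec}
|g'|+|\psi'|\le Cg,\qquad|\psi|\le C\ip x^{-2s}.
\end{equation}
Finally,
\begin{equation}\label{ham}
\ip{\I f,f'}=0\qquad\text{if }f\in Y\text{ and }\I f\in Y.
\end{equation}
To see this, note that $f\in C^\vartheta$ for some $\vartheta>2s$, so Fubini's theorem applies, and that for each $y$
$$\int f'(x)\,[f(x+y)+f(x-y)-2f(x)]\,dx=\int\big(f(x)f(x+y)-f(x)^2\big)'\,dx=0.$$

\subsection{The particle system}
For $\xi\in\R^l$ with increasing components, we set
$$d=d(\xi):=\min_i(\xi_{i+1}-\xi_i),\qquad\delta=\delta(\xi):=d^{-2s},$$
with $d=\infty$ and $\delta=0$ if $l=1$. Let $\one:=(1,\dots,1)$. Part (i) below is a standard estimate on the minimal distance, compare \cite{fim}.

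\begin{lem}\label{Lode}
Let $l\ge2$, and let $\xi,\zeta\in\R^l$ have increasing components.
\begin{itemize}
\item[(i)] If $\xi_{i+1}-\xi_i=d$, then $F_{i+1}(\xi)-F_i(\xi)\ge c\delta$.
\item[(ii)] $(F(\xi)-F(\zeta))\cdot(\xi-\zeta)\le0$.
\item[(iii)] The matrix $M=-DF(b)$ is symmetric, $M\one=0$, and $M\ge1-p$ on $\one^\perp$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The function $D(r):=r^{-2s}-(r+d)^{-2s}$ is decreasing, and
$$\frac{2s}\gamma(F_{i+1}-F_i)=2\delta-\sum_{j<i}D(\xi_i-\xi_j)-\sum_{j>i+1}D(\xi_j-\xi_{i+1}).$$
Each sum is at most $\sum_{n=1}^{l-1}D(nd)=(1-l^{-2s})\delta$.

(ii) Group the terms in pairs $i>j$, and use that $k$ is odd and decreasing on $(0,\infty)$.

(iii) Only the last claim needs a proof. By homogeneity, $Mb=2sF(b)=(1-p)b$. Let $\dot h=-Mh$ and $a_{ij}:=\gamma|b_i-b_j|^{-1-2s}$. The differences $h_{i+1}-h_i$ solve a linear system. In the $i$th equation, the coefficient of $h_{n+1}-h_n$ is $\sum_{j>n}(a_{i+1,j}-a_{ij})>0$ if $n>i$, and $\sum_{j\le n}(a_{ij}-a_{i+1,j})>0$ if $n<i$. Hence $e^{-tM}$ preserves the vectors with nondecreasing components. Now let $h\perp\one$ be an eigenvector with eigenvalue $\Lambda$. For large $K$ the vectors $Kb\pm h$ are nondecreasing, and therefore so are $Ke^{-(1-p)t}b\pm e^{-\Lambda t}h$ for all $t>0$. This forces $\Lambda\ge1-p$.
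\end{proof}

\subsection{Superpositions of distant layers}
From now on, a subscript $i$ on $u,\tilde u,g,\psi,\omega$ denotes translation by $\xi_i$, as in $u_i:=u(\cdot-\xi_i)$. We assume $d\ge4$ and set
$$z=z_\xi:=\sum_iu_i,\qquad\Theta_i:=\sum_{j\ne i}\tilde u_j,\qquad E:=W'(z)-\I z=W'(z)-\sum_iW'(u_i).$$
Note that $z-u_i-\Theta_i$ is integer valued. From $|W'(r+r')-W'(r)-W'(r')|\le C|rr'|$, Lemma \ref{Lu} and \eqref{conv}, we get
\begin{equation}\label{basic}
|E|\le C\delta\sum_j\ip{x-\xi_j}^{-2s},\qquad\ip{|W''(z)-W''(u_i)|,g_i}\le C\delta,\qquad\ip{g_i,g_j}\le\frac{C\delta}d\quad(i\ne j).
\end{equation}

\begin{lem}\label{Lforce}
We have $\displaystyle\gamma\ip{E,g_i}=F_i(\xi)+\gamma\lambda\sum_{j\ne i}\frac{\sgn(i-j)}{|\xi_i-\xi_j|^{4s}}+O(\delta^2d^{-\nu})$.
\end{lem}

\begin{proof}
Let $\Sigma_i:=\sum_{j\ne i}W'(u_j)$. By \eqref{pair}, it suffices to show that the integral of $Eg_i+\Sigma_i\omega_i$ is $O(\delta^2d^{-\nu})$. Where $|x-\xi_i|>d/2$, this function is bounded by $C\delta\big(\delta+\sum_{j\ne i}\ip{x-\xi_j}^{-2s}\big)g_i$, so this region contributes $O(\delta^2d^{-s})$ by \eqref{conv2}. Where $|x-\xi_i|\le d/2$, we have $\Theta_i=O(\delta)$, and Taylor's formula gives
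$$Eg_i+\Sigma_i\omega_i=\Big[W''(u_i)\big(\Theta_i-\Sigma_i/\beta\big)+\tfrac12W'''(u_i)\Theta_i^2+O(\delta^{2+\alpha})\Big]g_i .$$
In this region $\Theta_i-\Sigma_i/\beta$ and $\Theta_i^2$ are $O(\delta^2)$, and their derivatives are $O(\delta^2/d)$. We replace them by their values at $\xi_i$ and extend the integral to $\R$. The error is at most $C\delta^2\int\min\{|y|/d,1\}g(y)\,dy\le C\delta^2d^{-s}$. It remains to note that $\int W''(u)g=\int W'''(u)g=0$ by periodicity.
\end{proof}

\begin{lem}\label{Llin}
There exist $\eta_1,\mu,C>0$, depending only on $s,W,l$, with the following property. Let $\xi\in C^1([t_0,t_1])$ satisfy $\delta+|\dot\xi|\le\eta_1$, and let $f$ be a bounded function such that, for some $\rho(t)\ge0$,
$$\|f_t-\I f+W''(z)f\|+\max_i|\ip{f,g_i}|\le\eta_1\|f(t)\|+\rho(t)\qquad\text{on }[t_0,t_1].$$
Then $\displaystyle\|f(t)\|\le Ce^{-\mu(t-t_0)}\|f(t_0)\|+C\sup_{t_0\le\tau\le t}e^{-\mu(t-\tau)}\rho(\tau)$ on $[t_0,t_1]$.
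\end{lem}

\begin{proof}
Fix $T$ such that $Ce^{-cT}\le1/4$ in Lemma \ref{Lgap}. Let $\bar\rho$ be the supremum of $\rho$ on an interval $[\tau,\tau']$ of length at most $T$. By Gronwall's lemma, $\|f\|\le C_T(\|f(\tau)\|+\bar\rho)$ on this interval. By iteration, it is therefore enough to prove that, when $\tau'=\tau+T$,
\begin{equation}\label{step}
\|f(\tau+T)\|\le\big(\tfrac14+C_T\eta_1\big)\|f(\tau)\|+C_T\bar\rho,
\end{equation}
and then to choose $\eta_1$ with $C_T\eta_1\le1/4$.

Fix $x$, and let $\xi_i(\tau)$ be a center closest to $x$. Let $A^*:=W''(u(\cdot-\xi_i(\tau)))$, and let $f^*$ solve $f^*_t-\I f^*+A^*f^*=0$ with $f^*(\tau)=f(\tau)$. By Lemma \ref{Lgap}, $\|f^*(\tau+T)\|$ is bounded by the right side of \eqref{step}. The difference $f-f^*$ vanishes at time $\tau$, and
$$(\partial_t-\I+A^*)(f-f^*)=(A^*-W''(z))f+O(\eta_1\|f\|+\bar\rho).$$
If $|y-x|\le d(\tau)/4$, then $|y-\xi_j(\tau)|\ge d(\tau)/4$ for $j\ne i$, and so $|A^*-W''(z)|\le C_T\eta_1$ at $y$. The remaining points have mass at most $CT\delta(\tau)\le CT\eta_1$ for $P_t(x-\cdot)$, $t\le T$. By \eqref{kato}, $|f-f^*|(\tau+T,x)\le C_T(\eta_1\|f(\tau)\|+\bar\rho)$. This proves \eqref{step}.
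\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S3}

We first show that a solution which comes close to a superposition of distant layers keeps this form forever. Then we show that every solution does come that close.

\subsection{Solutions close to distant layers}
As in \cite{cp,cdd}, we define the centers by orthogonality conditions.

\begin{prop}\label{Pmod}
Let $l\ge1$. There exists $\eta_2>0$ such that, if a solution $v$ satisfies
\begin{equation}\label{enter}
\|v(t_0)-z_\zeta\|+\delta(\zeta)<\eta_2
\end{equation}
for some $t_0\ge1$ and some increasing $\zeta\in\R^l$, then $v=z_{\xi(t)}+\varphi$ for $t\ge t_0$, with $\xi\in C^1$ and $\ip{\varphi,g_i}=0$ for all $i$. If $l=1$, then $\|\varphi\|+|\dot\xi|\le Ce^{-\mu t}$. If $l\ge2$, then
\begin{equation}\label{first}
d\ge ct^p,\quad\|\varphi\|\le Ct^{p-1},\quad|\dot\xi-F(\xi)|\le Ct^{2p-2},\quad|\xi-bt^p|\le C+C\int_1^t\tau^{2p-2}d\tau .
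\end{equation}
The constants depend only on $s,W,l,t_0,\zeta$.
\end{prop}

\begin{proof}
The Jacobian matrix of $\xi\mapsto(\ip{v-z_\xi,g_i})_i$ is $\gamma^{-1}\mathrm{Id}+O(\delta+\|v-z_\xi\|)$. By the contraction principle, at time $t_0$ this map has a zero $\xi(t_0)=\zeta+O(\eta_2)$. By the implicit function theorem, the zero continues as a $C^1$ curve as long as $\delta+\|\varphi\|<\eta$. Here $\eta$ is a small constant, and $\eta_2$ will be chosen much smaller than $\eta$.

With $N:=W'(z+\varphi)-W'(z)-W''(z)\varphi=O(\varphi^2)$, we have
\begin{equation}\label{phi}
\varphi_t-\I\varphi+W''(z)\varphi=\sum_j\dot\xi_jg_j-E-N .
\end{equation}
We multiply by $g_i$, integrate, and use $\ip{\varphi_t,g_i}=\dot\xi_i\ip{\varphi,g_i'}$ and $\I g_i=W''(u_i)g_i$. This gives
\begin{equation}\label{mod}
\sum_j\dot\xi_j\ip{g_j,g_i}=\ip{E,g_i}+\dot\xi_i\ip{\varphi,g_i'}+\ip{(W''(z)-W''(u_i))\varphi+N,g_i}.
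\end{equation}
By \eqref{basic} and Lemma \ref{Lforce},
\begin{equation}\label{mod1}
\dot\xi=F(\xi)+O(\delta^2+\|\varphi\|^2).
\end{equation}
For small $\eta$, Lemma \ref{Llin} applies to \eqref{phi} with $\rho=C\delta$, and $e^{\mu t}\delta$ is nondecreasing because $|\dot\delta|\le C\delta|\dot\xi|$. Hence
\begin{equation}\label{phibound}
\|\varphi(t)\|\le C\eta_2e^{-\mu(t-t_0)}+C\delta(t).
\end{equation}
For $l=1$ we have $\delta=0$ and $F=0$, and the proof is complete.

For $l\ge2$, Lemma \ref{Lode}(i), \eqref{mod1} and \eqref{phibound} give $\dot d\ge c\delta-C_1\eta_2^2e^{-2\mu(t-t_0)}$ almost everywhere. So, for small $\eta_2$, the function $\bar d:=d+1-\frac{C_1}{2\mu}\eta_2^2e^{-2\mu(t-t_0)}$ satisfies $d\le\bar d\le d+1$, and its derivative is at least $c\bar d^{\,-2s}$. In particular $d\ge d(t_0)-1$, so $\delta+\|\varphi\|\le C\eta_2<\eta/2$ and the decomposition exists for all $t\ge t_0$. Integrating, we get $d\ge ct^p$. As $2sp=1-p$, the next two bounds in \eqref{first} follow from \eqref{phibound} and \eqref{mod1}. Finally, $\frac d{dt}|\xi-bt^p|\le|\dot\xi-F(\xi)|$ by Lemma \ref{Lode}(ii).
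\end{proof}

\subsection{Arbitrary initial data}
Let $\dot h=-W'(h)$. By \eqref{kato}, $v(t)-h(t)\le e^{\|W''\|t}P_t*(v^0-h(0))^+$. Therefore
\begin{equation}\label{ends}
\limsup_{x\to+\infty}v^0(x)\le h(0)\quad\text{implies}\quad\limsup_{x\to+\infty}v(t,x)\le h(t)\text{ for all }t>0.
\end{equation}
The same holds at $-\infty$ and for lower bounds.

Fix $\eta_0\in(0,1/4)$ such that $W''\ge\beta/2$ on $[-2\eta_0,2\eta_0]$. We use the barriers of Fife and McLeod \cite{fm}, built on a solution which may depend on time.

\begin{lem}\label{LFM}
Let $V$ be a solution such that, for $t\ge t_0$, $V_x\ge0$ everywhere and $V_x\ge c>0$ where $\operatorname{dist}(V,\Z)\ge\eta_0$. There exists $K$ such that any solution $v$ with $v(t_0,x)\le V(t_0,x+R)+\eta_0$ satisfies
$$v(t,x)\le V(t,x+R+K)+\eta_0e^{-\beta(t-t_0)/2}\qquad\text{for }t\ge t_0 .$$
The analogous statement holds for lower bounds.
\end{lem}

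\begin{proof}
Let $\rho:=e^{-\beta(t-t_0)/2}$ and $\overline v:=V(t,x+R+K(1-\rho))+\eta_0\rho$. Then
$$\overline v_t-\I\overline v+W'(\overline v)=\rho\Big(\frac{\beta K}2V_x+\eta_0\int_0^1\Big(W''(V+\tau\eta_0\rho)-\frac\beta2\Big)d\tau\Big).$$
Where $\operatorname{dist}(V,\Z)\le\eta_0$ both terms are nonnegative. Elsewhere the first one dominates if $K$ is large. So $v\le\overline v$. Lower bounds are symmetric.
\end{proof}

The next lemma removes the excursions of $v$ outside $[0,l]$, with no need to follow the collisions.

\begin{lem}\label{Lcollapse}
If $v^0\in\D_l$, then $\limsup_{t\to\infty}\sup_xv\le l$ and $\liminf_{t\to\infty}\inf_xv\ge0$.
\end{lem}

\begin{proof}
We prove the first claim. The second follows by applying it to $l-v(t,-x)$, with the potential $W(-\,\cdot)$.

Let $n\ge l$ be the least integer such that $\limsup_{t\to\infty}\sup_xv\le n$, and suppose $n>l$. Put $w:=v-n+1$. By \eqref{ends}, at some large time $w\le1+\eta_0/2$ on $\R$ and $w\le\eta_0/2$ for large $|x|$. At that time $w\le u(R\pm x)+\eta_0$ for large $R$. Lemma \ref{LFM} with $V=u$, applied to $w(t,\pm x)$, gives, for a larger $R$,
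\begin{equation}\label{tent}
w(t,x)\le\min\{u(R+x),u(R-x)\}+Ce^{-\beta t/2}.
\end{equation}
Let $\Omega$ be the set of locally uniform limits of $w(t_j)$ with $t_j\to\infty$. Let $a_*\le R$ be the infimum of the numbers $a$ such that all elements of $\Omega$ lie below $u(\cdot+a)$, and suppose $a_*>-\infty$. By compactness, each $w_1\in\Omega$ is the value at time $1$ of the solution starting from some $w_0\in\Omega$. By \eqref{tent},
$$u(\cdot+a_*)-w_0\ge\big(u(\cdot+a_*)-u(R-\cdot)\big)^+\not\equiv0 .$$
So \eqref{doeblin} and Lemma \ref{Lu} give $w_1\le u(\cdot+a_*)-cg\le u(\cdot+a_*-c')$, with $c,c'>0$ independent of $w_1$. This contradicts the definition of $a_*$.

Hence all elements of $\Omega$ are nonpositive. Together with \eqref{tent}, this gives $\limsup_{t\to\infty}\sup_xw\le0$, against the minimality of $n$.
\end{proof}

We also need a Liouville property, known for classical diffusion from \cite{bh}. The proof is a form of the squeezing method of \cite{chen}.

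\begin{lem}\label{Lliou}
If $w$ is a solution on $\R\times\R$ with $u(x-R)\le w(t,x)\le u(x+R)$, then $w(0)$ is a translate of $u$.
\end{lem}

\begin{proof}
For $|a|\le R$ the functions $g(\cdot+a)$ and $g$ are comparable. Suppose that $u(\cdot+a_-)\le w(t)\le u(\cdot+a_+)$ at some time $t$, with $-R\le a_-\le a_+\le R$. One of the numbers $\ip{w(t)-u(\cdot+a_-),g}$ and $\ip{u(\cdot+a_+)-w(t),g}$ is at least $c(a_+-a_-)$. If it is the first, \eqref{doeblin} gives
$$w(t+1)\ge u(\cdot+a_-)+c(a_+-a_-)g\ge u\big(\cdot+a_-+c'(a_+-a_-)\big).$$
If it is the second, the upper bound improves in the same way. So in one unit of time $a_+-a_-$ is multiplied by a fixed factor $1-c'<1$. Now start at $t=-n$ and let $n\to\infty$.
\end{proof}

\begin{prop}\label{Penter}
If $l\ge1$ and $v^0\in\D_l$, then \eqref{enter} holds for some $t_0$ and $\zeta$.
\end{prop}

\begin{proof}
Let $V$ be the solution with datum $z_{\zeta^0}$, where $\delta(\zeta^0)$ is very small. By comparison, $0\le V\le l$ and $V_x\ge0$. Since $\|E\|\le C\delta$, we have $\|V(1)-z_{\zeta^0}\|\le C\delta(\zeta^0)$. So Proposition \ref{Pmod} gives centers $\Xi(t)$ such that $\|V-z_\Xi\|$, $\delta(\Xi)$ and $|\dot\Xi|$ tend to $0$. As $V_{xx}$ is bounded, also $\|V_x-z_\Xi'\|\to0$. Thus $V$ satisfies the assumptions of Lemma \ref{LFM} for large times.

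By \eqref{ends} and Lemma \ref{Lcollapse}, at any large time $t$ we have $-\eta_0/2\le v\le l+\eta_0/2$ on $\R$, $v\le\eta_0/2$ near $-\infty$, and $v\ge l-\eta_0/2$ near $+\infty$. At such a time $V(t,x-R)-\eta_0\le v(t,x)\le V(t,x+R)+\eta_0$ for some $R$. Lemma \ref{LFM} gives, for a larger $R$,
\begin{equation}\label{trap}
z_{\Xi(t)}(x-R)-o(1)\le v(t,x)\le z_{\Xi(t)}(x+R)+o(1)\qquad\text{as }t\to\infty,
\end{equation}
uniformly in $x$. Along a sequence $t_n\to\infty$, for each $i$ the functions $v(t_n+t,\Xi_i(t_n)+x)-(i-1)$ converge locally uniformly to a solution as in Lemma \ref{Lliou}. At $t=0$ this solution equals $u(x-a_i)$ for some $a_i\in[-R,R]$.

Let $\zeta^n:=\Xi(t_n)+(a_1,\dots,a_l)$ and $R'>2R$. Within distance $R'$ of the centers, $v(t_n)-z_{\zeta^n}\to0$ uniformly. Elsewhere $|v(t_n)-z_{\zeta^n}|\le C(R')^{-2s}+o(1)$ by \eqref{trap}. Since $R'$ is arbitrary, $\|v(t_n)-z_{\zeta^n}\|+\delta(\zeta^n)\to0$.
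\end{proof}

\subsection{Proof of Theorem \ref{T1}}
If $l=0$, then $\|v(t)\|\to0$ by Lemma \ref{Lcollapse}. So $v$ eventually lies between two small solutions of $\dot h=-W'(h)=-\beta h+O(h^2)$, and these are $O(e^{-\beta t})$. The case $l=1$ follows from Propositions \ref{Penter} and \ref{Pmod}.\qed

\subsection{Proof of Theorem \ref{T2}}
By Propositions \ref{Penter} and \ref{Pmod}, $v=z_\xi+\varphi$ and \eqref{first} holds. Set
$$\cs_i:=pb_it^{p-1}=F_i(bt^p),\qquad B_i:=\{x:\ |x-\xi_i|\le t^{p/2}\}.$$
By \eqref{first}, $\delta$ is comparable to $t^{p-1}$, and
\begin{equation}\label{rough}
\xi=bt^p+O(t^{p-\nu}),\qquad\dot\xi_i=\cs_i+O(\delta t^{-\nu}),\qquad\|\varphi\|=O(\delta).
\end{equation}
Together with \eqref{tail}, this gives
\begin{equation}\label{Theta}
\Theta_i=-\frac{\cs_i}{\gamma\beta}+O(\delta t^{-\nu})\qquad\text{in }B_i .
\end{equation}

\noindent\emph{Step 1: the profile.}
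Let $r:=\varphi+\sum_j\cs_j\psi_j$. By \eqref{psidec} and $\ip{\psi,g}=0$, we have $\ip{r,g_i}=O(\delta^2)$. Also $(W''(z)-W''(u_j))\psi_j=O(\delta)$, because the first factor is $O(\delta)$ where $|x-\xi_j|\le d/2$ and the second is $O(\delta)$ elsewhere. So \eqref{phi} and \eqref{psi} give
$$r_t-\I r+W''(z)r=\sum_j(\dot\xi_j-\cs_j)g_j-\Big[E+\sum_j\frac{\cs_j}{\gamma\beta}\big(W''(u_j)-\beta\big)\Big]+O(\delta^2).$$
Outside $\bigcup_iB_i$, each term in the bracket is $O(\delta t^{-sp})$. In $B_i$ we have $E=(W''(u_i)-\beta)\Theta_i+O(\delta^2)$, so the bracket is $O(\delta t^{-\nu})$ by \eqref{Theta}. Lemma \ref{Llin} now gives $\|r\|=O(\delta t^{-\nu})$, which is \eqref{res}.

\smallskip\noindent\emph{Step 2: the law of motion.}
We evaluate the last two terms of \eqref{mod}. By Step 1,
$$\dot\xi_i\ip{\varphi,g_i'}=\cs_i^{\,2}\ip{g,\psi'}+O(\delta^2t^{-\nu}).$$
In the last term of \eqref{mod}, the complement of $B_i$ contributes $O(\delta^2t^{-\nu})$ by \eqref{conv2}. In $B_i$, Step 1 and \eqref{Theta} give
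\begin{align*}
(W''(z)-W''(u_i))\varphi+N&=W'''(u_i)\Big(\Theta_i\varphi+\frac{\varphi^2}2\Big)+O(\delta^{2+\alpha})\\
&=\cs_i^{\,2}\,W'''(u_i)\Big(\frac{\psi_i}{\gamma\beta}+\frac{\psi_i^2}2\Big)+O(\delta^2t^{-\nu}).
\end{align*}
Integrating by parts and using \eqref{psi} and \eqref{ham}, we find
$$\int W'''(u)\Big(\frac\psi{\gamma\beta}+\frac{\psi^2}2\Big)g=-\int W''(u)\Big(\frac1{\gamma\beta}+\psi\Big)\psi'=-\int\Big(\I\psi-g+\frac1\gamma\Big)\psi'=\ip{g,\psi'}.$$
The two terms therefore add up to $\kappa\cs_i^{\,2}/\gamma+O(\delta^2t^{-\nu})$. The left side of \eqref{mod} is $\dot\xi_i/\gamma+O(\delta^2/d)$. By Lemma \ref{Lforce}, we conclude that
\begin{equation}\label{law}
\dot\xi=F(\xi)+t^{2p-2}\,\mathfrak f+O(t^{2p-2-\nu}).
\end{equation}

\noindent\emph{Step 3: the positions.}
Let $h:=\xi-bt^p$. Then $F(\xi)=F(bt^p)-t^{-1}Mh+O(t^{-1-p}|h|^2)$. By \eqref{first}, the last term is $O(t^{3p-3})$ if $s<1/2$, and $O(t^{-1-p}\log^2t)$ if $s\ge1/2$. Since $1/3<p<1$, in both cases \eqref{law} becomes
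$$\dot h+t^{-1}Mh=t^{2p-2}\,\mathfrak f+O(t^{2p-2-\nu}).$$
If $s\ne1/2$, the equation without remainder is solved by $h^*:=et^{2p-1}$. If $s=1/2$, the vector $b^2:=(b_i^2)_i$ satisfies $\mathfrak f=\kappa b^2/4$ and, since $F(b)=b/2$,
$$(Mb^2)_i=\gamma\sum_{j\ne i}\Big(\frac{2b_i}{b_i-b_j}-1\Big)=b_i^2-\gamma(l-1).$$
So in this case we can take $h^*:=\frac\kappa4\big(b^2+\gamma(l-1)(\log t)\one\big)$.

We may assume $\nu<p$ and $\nu\ne2p-1$. Let $y$ be the component of $h-h^*$ along an eigenvector of $M$ with eigenvalue $\Lambda$. Then $\frac d{dt}(t^\Lambda y)=O(t^{\Lambda+2p-2-\nu})$. For the eigenvector $\one$, this gives $y=a+O(t^{2p-1-\nu})$. For the others, $\Lambda+2p-1-\nu\ge p-\nu>0$ by Lemma \ref{Lode}(iii), and so $y=O(t^{2p-1-\nu})$. This proves \eqref{pos}.\qed

\section{Proof of Theorem \ref{T3}}\label{S4}

For small $s$ the remainder in \eqref{law} is not integrable, so we cannot compare two solutions through their expansions. We linearize instead at the exact solution $v$. Let
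$$\LL:=\partial_t-\I+W''(v),$$
so that $\LL v_x=0$. We will cut $v_x$ into $l$ pieces, one for each layer. Since the pieces add up to an exact solution, a common translation of the layers produces no error.

\begin{prop}\label{Plin}
Let $l\ge2$ and let $v$ satisfy \eqref{enter}. If $\LL f=0$ for $t>0$ and $\|f(0)\|\le1$, then there exists $h_\infty\in\R$ such that $|h_\infty|\le C$ and
$$\|f(t)-h_\infty v_x(t)\|\le Ct^{p-1}\qquad\text{for }t\ge1.$$
The constant $C$ depends only on $s,W,l,t_0,\zeta$ and a bound for $\|v^0\|$.
\end{prop}

\begin{proof}
We work for $t\ge t_1$, where $t_1$ is large and has the same dependence as $C$. We use \eqref{rough} and the intervals $B_i$. Applying Lemma \ref{Ldecay} to $\LL v_x=0$, and then to $\LL v_{xx}=-W'''(v)v_x^2$, we get
\begin{equation}\label{vx}
|v_x|+|v_{xx}|\le C\sum_jg_j+Ce^{-\beta t/4}.
\end{equation}
Fix a small $\varrho>0$ and smooth functions $X_1,\dots,X_l$, with sum $1$ and compactly supported derivatives, such that on $[b_j-4\varrho,b_j+4\varrho]$ we have $X_j=1$ and $X_i=0$ for $i\ne j$. Set $\chi_i:=X_i(t^{-p}x)$ and $w_i:=\chi_iv_x$. We claim that
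\begin{equation}\label{wi}
\gamma\ip{w_i,g_j}=\mathrm{Id}_{ji}+O(\delta),\qquad\|\LL w_i\|\le\frac Ct,\qquad\gamma\ip{\LL w_i,g_j}=\frac{M_{ji}}t+O(t^{-1-\nu}).
\end{equation}

The first claim holds because $\ip{v_x,g_j}=\sum_n\ip{g_n,g_j}-\ip{\varphi,g_j'}=\gamma^{-1}+O(\delta)$, and $\chi_i$ is constant within distance $D:=\varrho t^p$ of $\xi_j$. For the other two, we compute
$$\LL w_i(x)=\partial_t\chi_i(x)\,v_x(x)-\mathrm{PV}\!\int\frac{(\chi_i(y)-\chi_i(x))\,v_x(y)}{|x-y|^{1+2s}}\,dy .$$
The first term is $O(1/t)$. By \eqref{vx}, so is the part of the integral with $|y-x|>D$. The part with $|y-x|\le D$ vanishes if $|x-b_jt^p|\le3D$ for some $j$. Otherwise all these $y$ are at distance at least $D$ from the centers, so $|v_x|+|v_{xx}|\le C/t$ there. As $\chi_i$ is bounded in $C^2$, this part is again $O(1/t)$. This proves the second claim.

Now let $x\in B_j$. Then $\partial_t\chi_i(x)=0$, and the integrand vanishes for $|y-x|\le D$. By \eqref{vx}, the points $y\notin\bigcup_nB_n$ contribute $O(t^{-1-\nu})$. For $y\in B_n$ with $n\ne j$, we have $|x-y|^{-1-2s}=t^{-1}|b_j-b_n|^{-1-2s}+O(t^{-1-\nu})$, while $\int_{B_n}v_x=1+O(t^{-\nu})$ and $\int_{B_n}|v_x|\le C$. Hence $\gamma\LL w_i=M_{ji}/t+O(t^{-1-\nu})$ in $B_j$. Together with the second claim, this gives the third.

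By \eqref{wi}, we can write $f=\sum_ih_i(t)w_i+r$, with $\ip{r,g_j}=0$ for all $j$. Let $h^\perp$ be the projection of $h$ on $\one^\perp$. Since $\sum_i\LL w_i=0$,
\begin{equation}\label{Lr}
\LL r=-\sum_i\dot h_iw_i-\sum_ih_i^\perp\LL w_i .
\end{equation}
Moreover $\ip{\LL r,g_j}=\dot\xi_j\ip{r,g_j'}+\ip{(W''(v)-W''(u_j))r,g_j}=O(\delta\|r\|)$. Testing \eqref{Lr} with $g_j$, we thus obtain
\begin{equation}\label{hdot}
\dot h=-t^{-1}Mh^\perp+O\big(t^{-1-\nu}|h^\perp|+\delta\|r\|\big).
\end{equation}
Going back to \eqref{Lr}, we get $\|\LL r\|\le C|h^\perp|/t+C\delta\|r\|$. Let
$$Q(t):=1+\sup_{t_1\le\tau\le t}\tau^{1-p}|h^\perp(\tau)|.$$
Since $W''(v)-W''(z)=O(\delta)$, Lemma \ref{Llin} gives $\|r(t)\|\le Ct^{p-2}Q(t)$. By \eqref{hdot} and Lemma \ref{Lode}(iii),
$$\frac d{dt}\big(t^{1-p}|h^\perp|\big)\le C\big(t^{-1-\nu}+t^{p-2}\big)Q(t).$$
The coefficient is integrable, so $Q$ is bounded by Gronwall's lemma. Then $\|r\|+|\dot h|\le Ct^{p-2}$ and $h^\perp\to0$. Hence $h=h_\infty\one+O(t^{p-1})$ for some $h_\infty\in\R$, and the result follows from $\sum_iw_i=v_x$.
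\end{proof}

We now prove Theorem \ref{T3}. The set $\D_l$ is convex. For $\theta\in[0,1]$, let $v^\theta$ be the solution with datum $(1-\theta)v(0)+\theta\tilde v(0)$. For each $t$, the map $\theta\mapsto v^\theta(t)\in L^\infty$ is $C^1$, and $f^\theta:=\partial_\theta v^\theta$ solves the equation linearized at $v^\theta$, with datum $\tilde v(0)-v(0)$.

By Proposition \ref{Penter}, each $v^\theta$ satisfies \eqref{enter} for some pair $(t_0,\zeta)$. This condition is open in $\theta$, so finitely many pairs suffice. Proposition \ref{Plin} then gives a bounded function $h_\infty(\theta)$ such that
$$\|f^\theta(t)-h_\infty(\theta)v^\theta_x(t)\|\le Ct^{p-1}\qquad\text{for all }t\ge1,\ \theta\in[0,1].$$
For fixed $t$, both $f^\theta(t)$ and $v_x^\theta(t)$ are continuous in $\theta$, and $\|v_x^\theta(t)\|\ge c$ for large $t$. It follows that $h_\infty$ is continuous. With $a(\theta):=\int_0^\theta h_\infty$, we obtain
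$$\Big|\frac d{d\theta}\,v^\theta(t,x-a(\theta))\Big|\le Ct^{p-1}.$$
Integrating in $\theta$ gives the desired estimate, with $a=a(1)$.

Finally, let $\tilde v(t):=v(t+1)$, whose datum is in $\D_l$ by \eqref{ends}. By \eqref{res} and \eqref{rough}, $\tilde v-v=-\sum_i\cs_ig_i+O(t^{p-1-\nu})$. So only $a=0$ gives convergence, and $\|\tilde v(t)-v(t)\|\ge ct^{p-1}$ for large $t$.\qed

\section{Proof of Theorem \ref{T4}}\label{S5}

Let $l=2m$ and $|x|\le R$. All the $b_j$ are nonzero, and for large $t$ we have $v-m=\sum_j\tilde u_j+\varphi$. We write \eqref{phi} as
$$\varphi_t-\I\varphi+A\varphi=\sum_j\dot\xi_jg_j-E,\qquad A:=\int_0^1W''(z+\tau\varphi)\,d\tau.$$
By \eqref{basic}, Lemma \ref{Ldecay} applies with $q=2s$ and $\vartheta=1-p$, and gives $\varphi(t,x)=O(t^{2p-2})$. The symmetry of $b$ gives $\sum_jk(-b_jt^p)=0$. Therefore, by \eqref{tail},
$$|v(t,x)-m|\le Ct^{2p-2}+Ct^{-1}\big(1+R+|\xi-bt^p|\big),$$
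and (i) follows from \eqref{pos}.

Now let $l=2m+1$. Then $b_{m+1}=0$, and $v=m+u(x-\xi_{m+1})+o(1)$ locally uniformly. So we only need the limit of $\xi_{m+1}$. For $s\ge1/2$, it is read from \eqref{pos}.

Let $s<1/2$. The matrix $M$ commutes with the reversal of the indices. The part of $\mathfrak f$ containing $\lambda$ is odd under this reversal, so it does not contribute to $e_{m+1}$. Thus
$$e_{m+1}=\kappa p^2\big[(2p-1+M)^{-1}b^2\big]_{m+1}.$$
For large $K$, the matrix $K-(2p-1+M)$ has positive entries and row sums $K-(2p-1)<K$. By the Neumann series, $(2p-1+M)^{-1}$ has positive entries. Hence $e_{m+1}$ has the sign of $\kappa$, and (iii) follows from \eqref{pos}.

It remains to treat even $W$. In this case $u(-x)=1-u(x)$, and
$$\tilde v(t,x):=l-v(t,-x)=\sum_iu(x+\xi_i)+o(1)$$
is a solution with datum in $\D_l$. By Theorem \ref{T3}, $\|v(t,\cdot)-\tilde v(t,\cdot-2a)\|\to0$ for some $a$. Evaluating at $x=\xi_{m+1}(t)$ gives $u(2\xi_{m+1}-2a)\to\frac12$, that is, $\xi_{m+1}\to a$.\qed

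\section{Proof of Theorem \ref{T5}}\label{S6}

Let $\W_n$ be the set of trigonometric polynomials of degree at most $n$ in $\W$. It is a convex open subset of the space of the trigonometric polynomials $Q$ of degree at most $n$ with $Q(0)=Q'(0)=0$. The union of the $\W_n$ is dense in $\W$ for the $C^3$ norm.

Let $\phi$ be obtained from $\gamma\psi+1/\beta$ by adding the multiple of $g$ which makes $\ip{\phi,g}=0$. By \eqref{psi} and \eqref{kappa},
\begin{equation}\label{phieq}
\phi\in Y,\qquad L\phi=1-\gamma g,\qquad\phi(\pm\infty)=1/\beta,\qquad\kappa=2\ip{g,\phi'}.
\end{equation}
These properties are unchanged by adding any multiple of $g$ to $\phi$.

\begin{lem}\label{Lan}
The function $\kappa$ is continuous on $\W$ and real analytic on each $\W_n$.
\end{lem}

\begin{proof}
Fix $W\in\W$, and denote by hats the objects associated with a nearby $\hat W\in\W$. The space $Y$ is a Banach algebra, and convolution with $G$ is bounded on it by \eqref{conv}. For $(f,c)\in Y\times\R$, define
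$$\mathcal F(f,c,\hat W):=\big(f-G*(\beta f-\hat W'(f)+cg),\ \ip{f-u,g}\big)\in Y\times\R.$$
This map and its differential in $(f,c)$ are continuous, and they are analytic when $\hat W$ ranges in $\W_n$. We have $\mathcal F(u,0,W)=0$, and the differential at this point is
$$\mathcal A(f,c)=\big(f-G*((\beta-W''(u))f+cg),\ \ip{f,g}\big).$$
It is injective, since $Lf=cg$ forces $c=0$ and $f\in\R g$. It is surjective, since $\mathcal A(f,c)=(h,a)$ is solved by $f=h+L^{-1}[(\beta-W''(u))h+cg]+c'g$ for suitable $c$ and $c'$.

The implicit function theorem gives $(\hat u,\hat c)$ near $(u,0)$ with $\I\hat u=\hat W'(\hat u)-\hat cg$. The limits $\hat u(\pm\infty)$ are zeros of $\hat W'$ close to $0$ and $1$, so they equal $0$ and $1$. Multiplying by $\hat u'$ and using \eqref{ham}, we get $\hat c=0$. By Theorem \ref{T1}, $\hat u$ is then a translate of the layer solution of $\hat W$. Since $\kappa$ is invariant under translations, we can compute it from $\hat u$.

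The differential $\hat{\mathcal A}$ at $(\hat u,0,\hat W)$ is still invertible. With $\hat g:=\hat u'$, and $\hat\phi$ normalized by $\ip{\hat\phi,g}=0$, we have
$$(\hat g,0)=\hat{\mathcal A}^{-1}\big(0,\ip{\hat u',g}\big),\qquad(\hat\phi,0)=\hat{\mathcal A}^{-1}\big(G*(1-\hat\gamma\hat g),0\big).$$
So $\hat u,\hat g,\hat\phi\in Y$ depend continuously on $\hat W\in\W$, and analytically on $\hat W\in\W_n$. The same is then true of $\hat\kappa=2\ip{\hat g,\hat\phi'}$.
\end{proof}

\begin{prop}\label{Pnonzero}
For some $n$, the function $\kappa$ does not vanish identically on $\W_n$.
\end{prop}

We postpone the proof to the Appendix. By Lemma \ref{Lan}, the set $\{\kappa\ne0\}$ is open in $\W$. The sets $\W_n$ are connected and increase with $n$. So, by analyticity and Proposition \ref{Pnonzero}, $\{\kappa\ne0\}$ is dense in $\W_n$ for all large $n$, and hence in $\W$.\qed

\section*{Appendix. Proof of Proposition \ref{Pnonzero}}
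\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Suppose that $\kappa=0$ on every $\W_n$. We compute the first variation of $\kappa$ at $W(r):=1-\cos(2\pi r)$. For this potential $g$ and $\phi$ are even, and $L$ preserves parity. Define
$$\chi:=L^{-1}g',\qquad\Upsilon:=L^{-1}(\phi'+\gamma\chi),\qquad Z:=\frac{\chi\phi}g-\Upsilon .$$
These functions are odd. Both $\chi$ and $\Upsilon$ are $O(g)$, so $Z$ is bounded.

\smallskip\noindent\emph{Step 1: $Z=0$.}
Let $Q$ be a trigonometric polynomial with $Q(0)=Q'(0)=0$. In this step a dot denotes the derivative at $\tau=0$ along $W+\tau Q$, with the normalizations of Lemma \ref{Lan}. Then $\dot u=-L^{-1}[Q'(u)]$ and, with $U:=Q''(u)+W'''(u)\dot u$,
$$L\dot g=-Ug,\qquad L\dot\phi=-\dot\gamma g-\gamma\dot g-U\phi .$$
From \eqref{phieq} and the symmetry of $L$,
$$0=\frac{\dot\kappa}2=\ip{\dot g,\phi'}-\ip{\chi,L\dot\phi}=\ip{\dot g,L\Upsilon}+\ip{\chi\phi,U}=\ip{Z,gU}.$$
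That is,
\begin{equation}\label{var}
\big\langle Z,\ gQ''(u)-gW'''(u)L^{-1}[Q'(u)]\big\rangle=0 .
\end{equation}
By density, \eqref{var} holds for every $1$-periodic $Q\in C^2$ with $Q(0)=Q'(0)=0$.

Given $\zeta\in C_c^\infty(\R)$, define $Q$ on $[0,1]$ by $Q(0)=0$ and $Q'(u)=-L\zeta$. Then $Q(1)=-\ip{L\zeta,g}=0$. Since $L\zeta=O(\ip x^{-1-2s})$ and $(L\zeta)'=O(\ip x^{-2-2s})$, both $Q'(u)$ and $Q''(u)=-(L\zeta)'/g$ tend to $0$ at $\pm\infty$. So the periodic extension of $Q$ is admissible in \eqref{var}. For this $Q$,
$$gQ''(u)=-L\zeta'-W'''(u)g\zeta,\qquad L^{-1}[Q'(u)]=-\zeta+\gamma\ip{\zeta,g}g,$$
and \eqref{var} becomes
$$\ip{Z,L\zeta'}+\gamma\ip{\zeta,g}\ip{Z,W'''(u)g^2}=0.$$
Using $Lg'=-W'''(u)g^2$ and the derivative of the equation in \eqref{phieq}, we find
$$\ip{Z,W'''(u)g^2}=\ip{\chi,W'''(u)g\phi}+\ip{\phi'+\gamma\chi,g'}=\ip{\chi,W'''(u)g\phi+L\phi'+\gamma g'}=0.$$
Hence $\ip{Z,L\zeta'}=0$ for all $\zeta\in C_c^\infty(\R)$, so the distribution $LZ$ is constant. Being odd, it vanishes. Then $Z\in\R g$, and $Z=0$ because $Z$ is odd.

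In particular $\chi\phi=g\Upsilon$. Since $\phi(\pm\infty)\ne0$, we obtain
\begin{equation}\label{fast}
\chi=O(\ip x^{-2-4s}).
\end{equation}

\noindent\emph{Step 2: \eqref{fast} is impossible.}
Let $\mathcal K$ be the cone of bounded odd functions which are nonpositive on $(0,\infty)$. It is preserved by convolution with $P_t$, which is even and decreasing in $|x|$. It is also preserved by multiplication by the even nonnegative function $\|W''\|-W''(u)$. Iterating Duhamel's formula, we see that $e^{-tL}$ preserves $\mathcal K$, and hence so does $L^{-1}$. Now $-W'''(u)g^2=(2\pi)^3\sin(2\pi u)g^2\in\mathcal K$. Therefore $g'\in\mathcal K$, and then $\chi\in\mathcal K$.

Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For $R\ge1$, set $\zeta_R:=\zeta(\cdot/R)$. If $0<x<R$, then
$$L\zeta_R(x)=-\int_R^\infty\zeta_R(y)\big(|x-y|^{-1-2s}-|x+y|^{-1-2s}\big)\,dy\le0 .$$
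So $\chi L\zeta_R\ge0$ on $(-R,R)$, while $\|L\zeta_R\|\le C$. By \eqref{fast} and Lemma \ref{Lu},
$$-CR^{-1-4s}\le\ip{\chi,L\zeta_R}=\ip{g',\zeta_R}=-\ip{g,\zeta_R'}\le-cR^{-1-2s}.$$
This is false for large $R$, and the proposition follows.\qed

\begin{thebibliography}{99}

\bibitem{ak} F. Achleitner and C. Kuehn, \emph{Traveling waves for a bistable equation with nonlocal diffusion}, Adv. Differential Equations 20 (2015); arXiv:1312.6304.

\bibitem{bh} H. Berestycki and F. Hamel, \emph{Generalized travelling waves for reaction-diffusion equations}, Contemp. Math. 446 (2007), 101--123.

\bibitem{bs} F. Bethuel and D. Smets, \emph{The motion law of fronts for scalar reaction-diffusion equations with multiple wells: the degenerate case}, arXiv:1312.4980.

\bibitem{cs} X. Cabr\'e and Y. Sire, \emph{Nonlinear equations for fractional Laplacians II: existence, uniqueness, and qualitative properties of solutions}, Trans. Amer. Math. Soc. 367 (2015), 911--941.

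\bibitem{cp} J. Carr and R. L. Pego, \emph{Metastable patterns in solutions of $u_t=\ep^2u_{xx}-f(u)$}, Comm. Pure Appl. Math. 42 (1989), 523--576.

\bibitem{chen} X. Chen, \emph{Existence, uniqueness, and asymptotic stability of traveling waves in nonlocal evolution equations}, Adv. Differential Equations 2 (1997), 125--160.

\bibitem{cdd} M. Cozzi, J. D\'avila and M. del Pino, \emph{Long-time asymptotics for evolutionary crystal dislocation models}, Adv. Math. 371 (2020); arXiv:1907.01491.

\bibitem{dfv} S. Dipierro, A. Figalli and E. Valdinoci, \emph{Strongly nonlocal dislocation dynamics in crystals}, Comm. Partial Differential Equations 39 (2014), 2351--2387.

\bibitem{dpv} S. Dipierro, G. Palatucci and E. Valdinoci, \emph{Dislocation dynamics in crystals: a macroscopic theory in a fractional Laplace setting}, Comm. Math. Phys. 333 (2015), 1061--1105.

\bibitem{fm} P. C. Fife and J. B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Ration. Mech. Anal. 65 (1977), 335--361.

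\bibitem{fim} N. Forcadel, C. Imbert and R. Monneau, \emph{Homogenization of some particle systems with two-body interactions and of the dislocation dynamics}, Discrete Contin. Dyn. Syst. 23 (2009), 785--826.

\bibitem{gl} Y. Gao and J.-G. Liu, \emph{Long time behavior of dynamic solution to Peierls--Nabarro dislocation model}, arXiv:1907.02002.

\bibitem{gm} M. d. M. Gonz\'alez and R. Monneau, \emph{Slow motion of particle systems as a limit of a reaction-diffusion equation with half-Laplacian in dimension one}, Discrete Contin. Dyn. Syst. 32 (2012), 1255--1286.

\bibitem{hm} M. Hairer and J. C. Mattingly, \emph{Yet another look at Harris' ergodic theorem for Markov chains}, Progr. Probab. 63 (2011), 109--117.

\bibitem{mnw} L. Ma, H.-T. Niu and Z.-C. Wang, \emph{Global asymptotic stability of traveling waves to the Allen--Cahn equation with a fractional Laplacian}, Commun. Pure Appl. Anal. 18 (2019).

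\bibitem{mp} P. van Meurs and S. Patrizi, \emph{Discrete dislocation dynamics with annihilation as the limit of the Peierls--Nabarro model in one dimension}, SIAM J. Math. Anal. 56 (2024); arXiv:2209.06709.

\bibitem{psv} G. Palatucci, O. Savin and E. Valdinoci, \emph{Local and global minimizers for a variational energy involving a fractional norm}, Ann. Mat. Pura Appl. 192 (2013), 673--718.

\bibitem{pv2} S. Patrizi and E. Valdinoci, \emph{Crystal dislocations with different orientations and collisions}, Arch. Ration. Mech. Anal. 217 (2015), 231--261.

\bibitem{pv3} S. Patrizi and E. Valdinoci, \emph{Relaxation times for atom dislocations in crystals}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{pv} S. Patrizi and E. Valdinoci, \emph{Long-time behavior for crystal dislocation dynamics}, Math. Models Methods Appl. Sci. 27 (2017); arXiv:1609.04441.

\bibitem{risler} E. Risler, \emph{Global relaxation of bistable solutions for gradient systems in one unbounded spatial dimension}, arXiv:1604.00804.

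\bibitem{zol} V. M. Zolotarev, \emph{One-dimensional stable distributions}, Transl. Math. Monogr. 65, Amer. Math. Soc., 1986.

\end{thebibliography}

\end{document}
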